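\documentclass[french,english,12pt]{amsart}
\usepackage{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\gQ}{\mathfrak{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
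\newtheorem{remark}{Remark}

\begin{document}

\title[Artin functions of arbitrarily fast growth]{Fonctions de Artin \`a croissance arbitrairement rapide\\
\vspace{0.6cm}
Artin functions of arbitrarily fast growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\selectlanguage{french}
\begin{abstract}
En dimension au moins trois, il n'existe aucune majoration g\'en\'erale des fonctions de Artin : toute fonction de $\N$ dans $\N$ est major\'ee par la fonction de Artin d'un polyn\^ome homog\`ene \`a z\'ero isol\'e, de degr\'e et de nombre de variables fix\'es. En dimension deux et en \'egale caract\'eristique nulle, au contraire, toute fonction de Artin est major\'ee par une exponentielle it\'er\'ee.
\end{abstract}
\selectlanguage{english}
\begin{abstract}
We show that in dimension at least three there is no general bound in the strong Artin approximation theorem. Over any complete local domain of dimension at least three, every function from $\N$ to $\N$ lies below the Artin function of a homogeneous polynomial with an isolated zero, of fixed degree and in a fixed number of unknowns. Over $\mathbb C[[T_1,T_2,T_3]]$ the coefficients can be taken convergent. In dimension two and equal characteristic zero, on the contrary, every Artin function is bounded by an iterated exponential. We give applications to diophantine approximation and to the Artin functions of analytic germs.
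\end{abstract}

\section{Introduction}

The strong approximation theorem goes back to M. Artin, and was extended by J. Wavrik, G. Pfister and D. Popescu. It reads as follows.

\begin{theorem}\cite{Ar1,Wa,PP,Po}
Let $(A,\m)$ be a complete Noetherian local ring and $I$ an ideal of $A[X_1,\dots,X_n]$. There is a function $\beta:\N\to\N$ such that, for all $i\in\N$ and $x\in A^n$,
$$I(x)\subset\m^{\beta(i)+1}\ \Longrightarrow\ \exists\,\ovl x\in A^n,\quad I(\ovl x)=0\ \text{ and }\ \ovl x\equiv x \bmod \m^{i+1}.$$
\end{theorem}

Here $I(x)$ is the ideal of the values at $x$ of the elements of $I$. The least such function is the Artin function $\beta_I$. The same statement and definition apply to ideals of $A[[X]]$, the coordinates of $x$ being then taken in $\m$. The main case is $A=\OO_N=\Bbbk[[T_1,\dots,T_N]]$, where $\Bbbk$ is a field.

For $N=1$, Artin functions have affine bounds, by a theorem of M.~J. Greenberg \cite{Gr}. This was conjectured to hold for all $N$, until G. Rond \cite{R1} showed that the Artin function of $X^2-ZY^2$ is at least quadratic for $N\geq2$. What remains is a problem raised by Artin \cite{Ar2} (see the introduction of \cite{R4}):\\

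\textbf{Problem:} \textit{How fast can an Artin function grow?}\\

Upper bounds are known in particular cases:\\
- if the equations belong to $\Bbbk[T,X]$, there is a bound depending only on $N$, $n$ and the degrees \cite{Ar1}, and it can be taken recursive \cite{La},\\
- homogeneous polynomials in two unknowns have affine bounds \cite{R2},\\
- for binomial systems there are doubly exponential bounds \cite{R3},\\
- for $N=2$ and equations in $\Bbbk[T,X]$, there is a bound which is doubly exponential in the order of contact of $x$ with the singular locus \cite{R4}.\\
As for lower bounds, the survey \cite{R5} records that no example of more than quadratic growth was known.\\

We prove that from dimension three on there is no bound at all:

\begin{theorem}\label{main}
Let $A$ be a complete Noetherian local domain of dimension at least $3$, and let $F:\N\to\N$ be any function. There is a homogeneous polynomial $P\in A[X_1,\dots,X_n]$, whose only zero in $A^n$ is the origin, such that
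$$\beta_P(i)\geq F(i)\qquad\text{for all }i\in\N.$$
The integer $n$ and the degree of $P$ do not depend on $F$. If $A=\OO_N$ and $\Bbbk$ has characteristic zero, one can take $n=14$, $\deg P=180$, and coefficients in $\Q\{T_1\}[T_2,T_3]$.
\end{theorem}

Here $\Q\{T_1\}$ is the ring of series with rational coefficients and positive radius of convergence. The hypothesis on the dimension is sharp. Put $\exp_0(i)=i$ and $\exp_{d+1}(i)=2^{\exp_d(i)}$.

\begin{theorem}\label{two}
Assume that $\Bbbk$ has characteristic zero. Let $\BB$ be $\OO_2[X]$ or $\OO_2[[X]]$, let $I$ be an ideal of $\BB$, and let $d\in\N$ be at least the Krull dimension of $(\BB/I)\otimes_{\OO_2}\Frac\OO_2$. There are constants $a,b$ such that
$$\beta_I(i)\leq\exp_d(ai+b)\qquad\text{for all }i\in\N.$$
\end{theorem}

In part \ref{interp} we build a homogeneous polynomial, depending on a parameter $\phi$, whose non-trivial zeros detect rational curves through a prescribed point of a surface. In part \ref{arcs} we find a surface on which such curves exist for certain values of $\phi$, none of them isolated, but not for most limits of these values. In characteristic zero it is a K3 surface. A construction of Liouville type then gives Theorem \ref{main} (part \ref{proofmain}). Part \ref{prooftwo}, which is independent of the previous ones, proves Theorem \ref{two}. The last part contains applications.

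Several ingredients have earlier sources. The link between homogeneous polynomials with an isolated zero and diophantine approximation is from \cite{R1}. Lacunary series were used in \cite{R6} to produce Chevalley functions of arbitrary growth, which is a problem with constraints on the variables. The use of elliptic curves, and of anisotropic forms to exclude poles, comes from work on Hilbert's tenth problem for function fields \cite{De,KR}. Our K3 surface is a twist of one of those studied in \cite{FLST}. The convergence of iterated commutators is an argument of \'E. Ghys \cite{Gh} (see also \cite{LR}), which was applied to Markoff surfaces in \cite{RR}. Lemma \ref{newton} is a quantitative variant of a result of R. Elkik \cite{El}.\\

In parts \ref{interp} to \ref{proofmain} the notation is as follows:
\begin{itemize}
\item $V$ is one of the rings $\Q[[t]]$, $\mathbb F_p[[t]]$, $\Z_p$. In the last case we put $t=p$. We give $V$ its $t$-adic topology.
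\item $K$ is the fraction field of $V$, and $L$ is a field containing $K$.
\item $z$ is an indeterminate, $B$ is the local ring $V[z]_{(t,z)}$, and $\n$ is its maximal ideal. Elements of $B$ can be evaluated at $z=0$ and at $z=t$, with values in $V$.
\end{itemize}

\begin{remark}\label{isol}
If the origin is the only zero of $P$, the definition gives (as in \cite{R1})
$$\beta_P(i)=\max\{\ord P(x)\ :\ x\not\equiv0\bmod\m^{i+1}\},$$
where $\ord$ is the $\m$-adic order.
\end{remark}

\begin{remark}
By Artin's uniform bound, Theorem \ref{main} cannot hold with coefficients in $\Bbbk[T]$. We do not know whether Theorem \ref{two} extends to positive or mixed characteristic. Our proof uses resolution of singularities.
\end{remark}

\section{Homogeneous polynomials and interpolation by rational functions}\label{interp}

Let $H\in V[z][U_1,U_2,U_3]$ have degree $e\geq1$ in $U$. Let $D_L$ be the set of $\phi=(\phi',\phi'')\in V^3\times V^3$ for which there is $f\in L(z)^3$, without poles at $0$ and $t$, such that
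$$H(z,f)=0,\qquad f(0)=\phi',\qquad f(t)=\phi''.$$
Let $D_B\subset D_L$ be the set of those $\phi$ for which $f$ can be taken in $B^3$.

\begin{proposition}\label{form}
Let $\ell\geq5$ be a prime number, invertible in $V$, such that $t$ is not an $\ell$-th power in $L$. Put $n=2\ell+4$. There is a polynomial $Q_\phi(z,X_1,\dots,X_n)$, homogeneous of degree $3e\ell$ in $X$, whose coefficients are polynomials over $V$ in $z$ and $\phi$, such that:
\begin{enumerate}
\item[(i)] if $\phi\in D_B$, then $Q_\phi$ has a non-trivial zero in $V[z]^n$;
\item[(ii)] if $\phi\in V^6\setminus D_L$, then $Q_\phi$ has no non-trivial zero in $L(z)^n$.
\end{enumerate}
\end{proposition}

The point is to express the absence of a pole by a homogeneous equation, and for this we need a lemma. Put $\chi(\lambda)=\lambda^\ell-z\lambda+t$. Let $\Nm(Y_0,\dots,Y_{\ell-1})$ be the norm of $\sum Y_j\lambda^j$ from $V[z][\lambda]/(\chi)$ to $V[z]$. It is a form of degree $\ell$ with coefficients in $\Z[t,z]$.

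\begin{lemma}\label{norm}
\textup{(a)} If $y\in L(z)^\ell$ is non-zero, then $\Nm(y)\neq0$, and its order at $z=0$ is divisible by $\ell$.

\textup{(b)} Every element of $1+\n$ is equal to $\Nm(y)$ for some $y\in K(z)^\ell$.
\end{lemma}

\begin{proof}[Proof of the lemma]
(a) After multiplying $y$ by a power of $z$, we may assume that $y(0)$ is defined and non-zero. The polynomial $\lambda^\ell+t$ is irreducible over $L$. Hence the value of $\Nm(y)$ at $z=0$ is the norm of a non-zero element of a field, and is not zero.

(b) The non-zero values of $\Nm$ on $K(z)^\ell$ form a group. It contains $t=\chi(0)$, which is the norm of $-\lambda$. It also contains $1+tV$, whose elements are $\ell$-th powers. So it is enough to treat a polynomial $s=1+s_1z+\cdots+s_dz^d\in V[z]$.

Let $C=V[\alpha]/(\alpha^d+s_1\alpha^{d-1}+\cdots+s_d)$. The norm of $1-\alpha z$ from $C[z]$ to $V[z]$ is $s$. The map $\mu\mapsto\alpha(\mu^\ell+t)$ is a contraction of $tC$. Let $\mu$ be its fixed point, and write $\mu^\ell+t=t\eps$ with $\eps\in1+tC$. Then
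$$\chi(\mu)=t\eps\,(1-\alpha z).$$
Consider the norm of $\mu-\lambda$ from $C[z][\lambda]/(\chi)$ to $V[z]$. Computed through $V[z][\lambda]/(\chi)$, it is a value of $\Nm$. Computed through $C[z]$, it is the norm of $\chi(\mu)$, that is $t^dN_{C/V}(\eps)\,s$. Since $N_{C/V}(\eps)\in1+tV$, the result follows.
\end{proof}

\begin{proof}[Proof of the proposition]
The unknowns are $W_0,\dots,W_3$ and two $\ell$-tuples $Y$, $Y'$. Put
\begin{equation}\label{deff}
f=\frac{(t-z)\phi'+z\phi''}{t}+z(z-t)\,\frac{(W_1,W_2,W_3)}{W_0},
\end{equation}
$$E_0=(tW_0)^eH(z,f),\qquad E_1=\sum_{j=0}^3z^jW_j^\ell-\Nm(Y).$$
Let $E_2$ be obtained from $E_1$ by replacing $z$ by $z-t$ everywhere and $Y$ by $Y'$. These are forms of degrees $e,\ell,\ell$ with coefficients in $V[\phi,z]$. We set
$$Q_\phi=E_0^{3\ell}+zE_1^{3e}+z^2E_2^{3e}.$$
Considering orders at $z=0$ modulo $3$, we see that the zeros of $Q_\phi$ in $L(z)^n$ are the common zeros of $E_0,E_1,E_2$.

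(i) Let $f\in B^3$ correspond to $\phi$. Dividing by $z$ and then by $z-t$, we write $f$ in the form (\ref{deff}) with $W_0=1$ and $W_1,W_2,W_3\in B$. Then $E_0=0$. By Lemma \ref{norm}(b) we can solve $E_1=0$ for $Y$. We can likewise solve $E_2=0$ for $Y'$, since $z\mapsto z-t$ is an automorphism of $B$. It remains to clear denominators.

(ii) Consider a non-trivial zero in $L(z)^n$. By Lemma \ref{norm}(a), the $W_j$ are not all zero. A non-zero term $z^jW_j^\ell$ has order congruent to $j$ modulo $\ell$ at $z=0$. So the order of $\sum z^jW_j^\ell$ is the least of the orders of its terms. By Lemma \ref{norm}(a) it is attained for $j=0$. Hence $W_0\neq0$, and for $j=1,2,3$ the order of $W_j/W_0$ is greater than $-j/\ell>-1$. Thus $W_j/W_0$ has no pole at $0$. By $E_2=0$ it has none at $t$. The triple $f$ given by (\ref{deff}) then shows that $\phi\in D_L$.
\end{proof}

\section{Approximation of arcs by rational curves}\label{arcs}

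We now choose $H$ so that most limits of certain points of $D_B$ lie outside $D_L$.

\begin{proposition}\label{sigma}
There are a polynomial $H$ and a non-empty set $\Sigma\subset D_B$ with the following property. For every $L$, there are closed subsets $Z_0,Z_1,\dots$ of $V^6$ such that:
\begin{enumerate}
\item[(i)] $\ovl\Sigma\cap D_L\subset\bigcup_jZ_j$;
\item[(ii)] for every $j$, the set $\Sigma\setminus Z_j$ is dense in $\Sigma$.
\end{enumerate}
If $V=\Q[[t]]$, the elements of the closure $\ovl\Sigma$ are convergent series, and
\begin{equation}\label{K3}
H=U_1^2-U_2^2+U_3^2+U_1U_2U_3+U_1^2U_2^2U_3^2.
\end{equation}
\end{proposition}

The case $V=\Q[[t]]$ rests on two lemmas about the surface $S$ defined by (\ref{K3}). The first says that $S$ has few rational curves. The second will produce rational curves with arbitrarily high contact.

\begin{lemma}\label{rigid}
The polynomial \textup{(\ref{K3})} is irreducible over $\mathbb C$. If $L\supset\Q$ and $f\in L(z)^3$ is a non-constant zero of $H$, then $\Theta(f)=0$ for some $\Theta\in\Q[U]\setminus(H)$.
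\end{lemma}

\begin{proof}
As a quadratic polynomial in $U_1$, $H$ has coprime coefficients. Its discriminant has initial form $4(U_2^2-U_3^2)$, so it is not a square. This proves irreducibility.

Suppose there is no such $\Theta$. The coefficients of $f$ generate the function field of a variety $M$ over $\Q$, and $f$ defines a dominant rational map $M\times\mathbb P^1\dashrightarrow S$ which does not contract the general line. So $S$ is uniruled, and its geometric genus is zero \cite[IV.1]{Ko}.

We now use a theorem of Khovanskii \cite{Kh}. Suppose that the Newton polytope of a polynomial in three variables has dimension $3$, and that for each face, including the polytope itself, the sum of the terms lying on that face has no singular zero in $(\mathbb C^*)^3$. Then the geometric genus of the surface is the number of interior lattice points of the polytope.

Here the polytope is the tetrahedron with vertices $(2,0,0)$, $(0,2,0)$, $(0,0,2)$, $(2,2,2)$, and $(1,1,1)$ is an interior point. On a proper face the exponents which occur are affinely independent, so the condition holds. At a singular zero of $H$ in the torus, put $\Pi=U_1U_2U_3$. The equations $H=U_j\,\partial H/\partial U_j=0$ give
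$$U_1^2=-U_2^2=U_3^2=\Pi^2=-\Pi/4.$$
The common value $m\neq0$ satisfies $m=16m^2$ and $m=-m^3$, which is impossible. So the geometric genus is positive, a contradiction.
\end{proof}

The polynomial $H$ is invariant under three involutions, each of which changes a single coordinate:
$$\sigma_1:U_1\mapsto-U_1-\frac{U_2U_3}{1+U_2^2U_3^2},\qquad
\sigma_2:U_2\mapsto-U_2+\frac{U_1U_3}{1-U_1^2U_3^2},$$
$$\sigma_3:U_3\mapsto-U_3-\frac{U_1U_2}{1+U_1^2U_2^2}.$$
Let $\mathcal G$ be the group generated by $a=(\sigma_1\circ\sigma_2)^2$ and $b=(\sigma_3\circ\sigma_2)^2$. Modulo terms of order $3$,
\begin{equation}\label{ab}
\begin{aligned}
a(U)&=(U_1-2U_2U_3,\ U_2-2U_1U_3,\ U_3),\\
b(U)&=(U_1,\ U_2-2U_1U_3,\ U_3-2U_1U_2).
\end{aligned}
\end{equation}
Thus the elements of $\mathcal G$ are rational maps over $\Q$, regular at the origin and tangent to the identity there.

They act on $\mathcal R=\Q[[U]]/(H)$, whose maximal ideal we denote by $\ga$. We identify the graded ring $\Q[U]/(U_1^2-U_2^2+U_3^2)$ of $\mathcal R$ with $\Q[\xi^2,\xi\eta,\eta^2]$ by
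$$U_1=\xi^2-\eta^2,\qquad U_2=\xi^2+\eta^2,\qquad U_3=2\xi\eta.$$
In particular $\mathcal R$ is a domain, of dimension $2$. Write $\{\psi,\psi'\}=\psi_\xi\psi'_\eta-\psi_\eta\psi'_\xi$.

If $g\in\mathcal G$ satisfies $(g^*-1)\ga\subset\ga^{j+1}$ with $j\geq1$, then $g^*-1$ induces a derivation of degree $j$ of the graded ring. We say that $g$ has \emph{type} $(m,q)$, where $m+q=2j+2$, if this derivation is $\{\psi,\cdot\}$ for a form
$$\psi\in\Q^*\xi^m\eta^q+(\eta^{q+1})$$
of degree $m+q$.

\begin{lemma}\label{comm}
There are $\rho>0$ and elements $h_k\in\mathcal G$, $k\in\N$, such that:
\begin{enumerate}
\item[(a)] $h_k$ has type $(2j_k+2,0)$, where $(j_k)$ is strictly increasing;
\item[(b)] the $h_k$ are holomorphic on the polydisc of radius $\rho$ in $\mathbb C^3$, and converge uniformly to the identity there.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{ab}), the derivations attached to $a$ and $b$ are $\{U_3^2/4,\cdot\}$ and $\{-U_1^2/4,\cdot\}$. So $a$ has type $(2,2)$ and $b$ has type $(4,0)$.

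The operator $g^*g'^*-g'^*g^*$ is the bracket of $g^*-1$ and $g'^*-1$. Hence the derivation attached to $[g,g']=gg'g^{-1}g'^{-1}$ is, up to sign, the bracket of the derivations attached to $g$ and $g'$. Moreover
$$\{\xi^m\eta^q,\xi^{m'}\eta^{q'}\}=(mq'-m'q)\,\xi^{m+m'-1}\eta^{q+q'-1}.$$
So if $g,g'$ have types $(m,q)$, $(m',q')$ and $mq'\neq m'q$, then $[g,g']$ has type $(m+m'-1,q+q'-1)$. Put
$$g_0=[a,b],\quad g_1=[a,[b,g_0]],\quad g_{k+2}=[g_{k+1},g_k],\quad h_k=[b,g_k].$$
Then $g_0$, $[b,g_0]$, $g_1$ have types $(5,1)$, $(8,0)$, $(9,1)$. By induction $g_k$ has type $(m_k,1)$, with $m_{k+2}=m_{k+1}+m_k-1>m_{k+1}$. Thus $h_k$ has type $(m_k+3,0)$, which proves (a).

For (b) we use the maximum norm, and write $\mathbb D_r$ for the open polydisc of radius $r$. Call $g$ \emph{$(r,\eps)$-small} if $g$ and $g^{-1}$ are holomorphic on $\mathbb D_r$ and differ from the identity there by at most $\eps$. Let $g$ be $(r,\eps)$-small and $g'$ be $(r,\eps')$-small, with $\eps,\eps'\leq\tau<r/4$. We claim that
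\begin{equation}\label{small}
[g,g']\ \text{ is }\ (r-4\tau,\ 2\eps\eps'/\tau)\text{-small}.
\end{equation}
Indeed, let $u\in\mathbb D_{r-4\tau}$ and $v=g^{-1}g'^{-1}(u)\in\mathbb D_{r-2\tau}$. With $\tilde g=g-\mathrm{id}$ and $\tilde g'=g'-\mathrm{id}$,
$$[g,g'](u)-u=gg'(v)-g'g(v)=\big(\tilde g(g'v)-\tilde g(v)\big)-\big(\tilde g'(gv)-\tilde g'(v)\big).$$
By Cauchy's estimate, $\tilde g$ and $\tilde g'$ are Lipschitz on $\mathbb D_{r-\tau}$ with constants $\eps/\tau$ and $\eps'/\tau$. The same argument applies to the inverse $[g',g]$, and (\ref{small}) follows.

Let $c=1/400$. After conjugating by a homothety, we may assume that $b,g_0,g_1$ are $(1,c/2)$-small. Apply (\ref{small}) to $g_{k+1},g_k$ with $\tau_k=2^{-k}/100$. By induction, $g_k$ is $(r_k,c2^{-k})$-small, where $r_0=r_1=1$ and $r_{k+2}=r_{k+1}-4\tau_k>9/10$. One more application, with $\tau=1/100$, shows that $h_k$ is $(1/2,2^{-k})$-small.
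\end{proof}

\begin{proof}[Proof of the proposition when $V=\Q{[[t]]}$]
The line $\gamma_0(z)=(z,z,0)$ lies on $S$. Let $\Gamma$ be the set of curves $\gamma=g\circ\gamma_0$, $g\in\mathcal G$, which are holomorphic on the disc $|z|<\rho/2$ and satisfy $\sup\|\gamma\|<\rho$ there. It contains $\gamma_0$. Its elements are zeros of $H$ with coordinates in $\Q[z]_{(z)}\subset B$, and are congruent to $\gamma_0$ modulo $z^2$. Put
$$\Sigma=\{(0,\gamma(t))\ :\ \gamma\in\Gamma\}\subset D_B.$$
The coefficients of $t^j$ in $\gamma(t)$ are bounded by $\rho(2/\rho)^j$. This bound passes to $t$-adic limits, so $\ovl\Sigma$ consists of convergent series.

For the $Z_j$ we take the sets $\{\phi:\Theta(\phi'')=0\}$, where $\Theta$ runs through the countable set $\Q[U]\setminus(H)$. Let $(0,\phi'')\in\ovl\Sigma\cap D_L$. If $\phi''=0$, it is a zero of $\Theta=U_1$. Otherwise the corresponding $f$ is not constant, and Lemma \ref{rigid} applies. This gives (i).

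To prove (ii), fix $\gamma=(\gamma_1,\gamma_2,\gamma_3)\in\Gamma$ and $\Theta$. By Lemma \ref{comm}, $h_k\circ\gamma$ belongs to $\Gamma$ for large $k$, and it is congruent to $\gamma$ modulo $z^{j_k+1}$. So it suffices to show that $\Theta(h_k\circ\gamma)\neq0$ for large $k$.

Write $\gamma_3=\omega(\gamma_1)$ with $\omega$ a series of order at least $2$, and put $\theta=U_3-\omega(U_1)$. Then $\theta(\gamma)=0$, and $\theta$ has initial form $2\xi\eta$. Let $\psi_k$ be the form attached to $h_k$. The element $h_k^*\theta-\theta$ lies in $\ga^{j_k+1}$, and its class is $\{\psi_k,2\xi\eta\}$. The tangent vector $(1,1,0)$ of $\gamma$ corresponds to $(\xi,\eta)=(1,0)$, and there this class takes the value $2\,(\partial\psi_k/\partial\xi)(1,0)\neq0$. Hence
$$\ord_z\theta(h_k\circ\gamma)=j_k+1.$$
The curve $h_k\circ\gamma$ defines a surjection $\mathcal R\to\Q[[z]]$, whose kernel $\mathfrak q_k$ is a prime of height one. The ring $\mathcal R/(\mathfrak q_k,\theta)$ has length $j_k+1$, so the $\mathfrak q_k$ are pairwise distinct. Since $H$ is irreducible, $\Theta$ is not zero in $\mathcal R$. It therefore lies in only finitely many $\mathfrak q_k$.
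\end{proof}

\begin{proof}[Proof of the proposition in residue characteristic $p$]
We use the formal group of an elliptic curve \cite[IV.1, VII.2]{Si}. In the coordinates $u=-x/y$, $w=-1/y$, the curve $y^2+xy=x^3+a_4x+a_6$ has the equation
\begin{equation}\label{ell}
w=u^3+uw+a_4uw^2+a_6w^3.
\end{equation}
Its $j$-invariant is
$$(1-48a_4)^3\big/\big(a_4^2-a_6-64a_4^3-432a_6^2+72a_4a_6\big).$$

First take $a_4=0$ and $a_6=t$. The points with $u,w\in tV$ form a group, which $u$ maps bijectively onto $tV$. This group is uncountable, so it contains a point $(u_0,w_0)$ of infinite order. We have $w_0\neq0$.

Now let $\mathcal E$ be the curve over $K(z)$ with $a_4=zw_0$ and $a_6=t-zu_0$. It passes through $\sigma=(u_0,w_0)$. Its $j$-invariant equals $1728$ at $z=\infty$, and equals $-1/(t+432t^2)\notin V$ at $z=0$, so it is not constant. By the Lang--N\'eron theorem \cite{LN}, an elliptic curve over $L(z)$ with non-constant $j$-invariant has a finitely generated group of rational points. Hence $\mathcal E(L(z))$ is countable.

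Let $H$ be the equation (\ref{ell}) of $\mathcal E$ in $(U_1,U_2)=(u,w)$; the variable $U_3$ does not occur. The first coordinate of $\phi'$ takes only countably many values on $D_L$. For the $Z_j$ we take the corresponding level sets of this coordinate in $V^6$. Then (i) holds.

For $m\in\N$ put $f_m=(u(m\sigma),w(m\sigma),0)$. The formal group of $\mathcal E$ over $\widehat B=V[[z]]$ shows that these coordinates lie in $\widehat B\cap K(z)=B$. Put
$$\Sigma=\{(f_m(0),f_m(t))\ :\ m\in\N\}\subset D_B.$$
In the formal group we have $[p](u)\in(p,u)u$. Thus $[p^k](u_0)\in\n^{k+1}\widehat B$, and $f_{m+p^k}$ tends to $f_m$ in $\widehat B^3$. The first coordinates of the $f_m(0)$ are pairwise distinct, by the choice of $(u_0,w_0)$. So $\Sigma$ has no isolated point, and each $Z_j$ contains at most one point of $\Sigma$. This gives (ii).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

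We first transfer the polynomials $Q_\phi$ to $A$. If $A$ contains a field, let $t$ be a non-zero element of $\m$. Otherwise let $t$ be the residue characteristic. This gives a local homomorphism $V\to A$ for one of our rings $V$.

The ring $A[1/t]$ is Jacobson, and its regular locus is open and non-empty. So it has a maximal ideal at which it is regular. This comes from a prime $\p$ of $A$ with $t\notin\p$ and $\dim A/\p=1$. As $A$ is a catenary domain, the regular ring $A_\p$ has dimension $\dim A-1\geq2$. Choose a regular system of parameters $y_1,y_2,\dots$ of $A_\p$ in $\p$.

The $\p A_\p$-adic valuation of $\Frac A$ is trivial on $K$. Its residue field is $L(z)$, where $z$ is the class of $y_1/y_2$ and $L$ is a purely transcendental extension of $\Frac(A/\p)$. Since $A/\p$ is a local domain of dimension one, $L$ has a discrete valuation which is positive on $t$. Hence every large prime $\ell$ satisfies the hypotheses of Proposition \ref{form}. Fix such an $\ell$, and take $H$, $\Sigma$, $Z_j$ from Proposition \ref{sigma}. For a fixed large integer $\delta$, put
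$$P_\phi(X)=y_2^{\delta}\,Q_\phi(y_1/y_2,X).$$
Its coefficients are polynomials in $\phi$ over $A$. It has two properties.

\begin{enumerate}
\item[(A)] \emph{For $c\in\Sigma$, the form $P_c$ has a non-trivial zero $x_c\in A^n$.} Indeed, substitute $y_1/y_2$ for $z$ in the zero given by Proposition \ref{form}(i), and multiply by a power of $y_2$. The result is non-zero because $y_1/y_2$ is transcendental over $K$.
\item[(B)] \emph{For $\phi\in\ovl\Sigma\setminus\bigcup Z_j$, the form $P_\phi$ has no non-trivial zero in $A^n$.} Otherwise, divide such a zero by a coordinate of least valuation and reduce to $L(z)$. Since $\phi\notin D_L$, this contradicts Proposition \ref{form}(ii).
\end{enumerate}

We may assume that $F$ is non-decreasing. We shall use two parameters, which make the Artin function large on alternate intervals. We construct points $c_j\in\Sigma$ and strictly increasing sequences of integers $n_j$, $M_j$ such that, for all $j\geq0$:
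\begin{enumerate}
\item $x_{c_j}\not\equiv0\bmod\m^{n_j+1}$;
\item $M_j\geq F(n_{j+1})$, and $c_j+t^{M_j}V^6$ does not meet $Z_{\lfloor j/2\rfloor}$;
\item $c_{j+2}\equiv c_j\bmod t^{M_j}$.
\end{enumerate}
Start with $c_0,c_1\in\Sigma\setminus Z_0$, and with $n_0<n_1$ satisfying (1). Suppose that $c_j\notin Z_{\lfloor j/2\rfloor}$, $c_{j+1}$ and $n_{j+1}$ have been chosen. Since $Z_{\lfloor j/2\rfloor}$ is closed, every large $M_j$ satisfies (2). Proposition \ref{sigma}(ii) then gives $c_{j+2}\in\Sigma\setminus Z_{\lfloor j/2\rfloor+1}$ satisfying (3), and every large $n_{j+2}$ satisfies (1).

Let $\phi_0=\lim c_{2j}$ and $\phi_1=\lim c_{2j+1}$. If $j\equiv\epsilon\bmod2$, then $\phi_\epsilon\equiv c_j\bmod t^{M_j}$. By (2), neither $\phi_0$ nor $\phi_1$ lies in $\bigcup Z_j$. Put
$$P=t^{F(n_0)}\,P_{\phi_0}P_{\phi_1}.$$
By (B), the origin is the only zero of $P$.

Let $n_j\leq i<n_{j+1}$ and $j\equiv\epsilon\bmod2$. Then
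$$P_{\phi_\epsilon}(x_{c_j})\equiv P_{c_j}(x_{c_j})=0\bmod t^{M_j},\qquad x_{c_j}\not\equiv0\bmod\m^{i+1}.$$
By Remark \ref{isol}, $\beta_P(i)\geq M_j\geq F(n_{j+1})\geq F(i)$. For $i<n_0$, the point $(1,0,\dots,0)$ gives $\beta_P(i)\geq F(n_0)\geq F(i)$.

The form $P$ has degree $6e\ell$ and $2\ell+4$ unknowns. If $A=\OO_N$ has characteristic zero, we can take $t=T_1$, $\p=(T_2,\dots,T_N)$, $y_1=T_2$, $y_2=T_3$, $e=6$ and $\ell=5$. The coefficients of $P$ are then polynomials over $\Z$ in $T_1,T_2,T_3$ and in the coordinates of $\phi_0,\phi_1$, which are convergent series in $T_1$.\qed

\section{Proof of Theorem \ref{two}}\label{prooftwo}

In this part $\Bbbk$ has characteristic zero, $R=\OO_2$, and $\BB$ is $R[X]$ or $R[[X]]$. In the second case the values of the $X_j$ are always taken in $\m$. The theorem will follow by induction from the next statement. It should be compared with the main theorem of \cite{R4}, where the coefficients are polynomials and the dependence on $r$ is doubly exponential.

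\begin{proposition}\label{loj}
Let $I$ be a prime ideal of $\BB$. There are an ideal $J\supsetneq I$ and an integer $C$ with the following property. For all $i,r\in\N$ and every $x$ such that
$$J(x)\not\subset\m^{r+1}\qquad\text{and}\qquad I(x)\subset\m^{C^{r+1}(i+r+1)},$$
the ideal $I$ has a zero congruent to $x$ modulo $\m^{i+1}$.
\end{proposition}

The idea is to lift $x$ approximately to a resolution of singularities, away from the closed point of $\Spec R$, and then to use Newton's method. Each of these steps needs a lemma. The first one constructs an approximate greatest common divisor.

\begin{lemma}\label{gcd}
Let $g_0,\dots,g_m\in R$, not all in $\m^{r+1}$, and let $C\geq3$ and $s_0>r$ be integers. There are an integer $s$ with $s_0\leq s\leq C^rs_0$, and elements $h,w_0,\dots,w_m\in R$, such that
$$\ord h\leq r,\qquad g_j\equiv hw_j\bmod\m^{(C-1)s},\qquad\m^{2s}\subset(w_0,\dots,w_m).$$
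\end{lemma}

\begin{proof}
Write $t=T_2$ and $\gb=(g_0,\dots,g_m)$. After renumbering and a linear change of variables, the initial form of $g_0$ has degree at most $r$ and is not divisible by $t$. Then $R/\gb$ is generated by $r$ elements over $\Bbbk[[t]]$. So it is a direct sum of $r$ modules $\Bbbk[[t]]/(t^{e_\nu})$, with $0\leq e_\nu\leq\infty$. One of the $r+1$ intervals $(C^js_0,C^{j+1}s_0]$, $0\leq j\leq r$, contains no $e_\nu$. Call it $(s,Cs]$, and put $s'=(C-1)s$.

Let $\gb'=\big((\gb,t^{Cs}):t^s\big)$. The module $R/\gb'\simeq t^s\big(R/(\gb,t^{Cs})\big)$ is free over $\Bbbk[[t]]/(t^{s'})$, of some rank $q\leq r$. Hence $(\gb',t)=(T_1^q,t)$, and there is $h\in\gb'$ with $h\equiv T_1^q\bmod t$. By Weierstrass division, $R/(h,t^{s'})$ has the same length as its quotient $R/\gb'$. Thus $\gb'=(h,t^{s'})$.

Since $\gb\subset\gb'$, we can write $g_j\equiv hw_j\bmod t^{s'}$. Since $t^sh\in(\gb,t^{Cs})$, and $h$ is not a zero divisor modulo $t^{s'}$, we get $t^s\in(w_0,\dots,w_m,t^{s'})$. As $s'>s$, it follows that $t^s\in(w_0,\dots,w_m)$.

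Finally, as $s'>r$, the initial form of $w_0$ divides that of $g_0$. So it has degree at most $r$ and is prime to $t$. Two coprime binary forms of degrees at most $s$ generate all forms of degree $2s$. By Nakayama's lemma, $\m^{2s}\subset(w_0,t^s)$.
\end{proof}

\begin{lemma}\label{newton}
Let $\gP$ be a prime ideal of $\CC=\BB[W_0,\dots,W_m]$ such that $\Spec(\CC/\gP)$ is regular outside $W=0$. There is an integer $C_1\geq1$ with the following property. If $s\geq1$ and $y=(x,w)$ satisfy
$$\m^s\subset(w_0,\dots,w_m)\qquad\text{and}\qquad\gP(y)\subset\m^{C_1s},$$
then $\gP$ has a zero congruent to $y$ modulo $\m^s$.
\end{lemma}

\begin{proof}
We may assume that $\gP$ has height $c\geq1$. Let $G$ be a column of generators of $\gP$. Let $DG$ be its Jacobian matrix with respect to $(X,W)$, and $D^+G$ its Jacobian matrix with respect to $(T,X,W)$. Let $\Delta$ and $\Delta^+$ be their ideals of $c\times c$ minors.

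We use the Jacobian criterion for polynomial rings over power series rings in characteristic zero \cite[\S40]{Ma}. For a prime $\gQ\supset\gP$, the ring $(\CC/\gP)_\gQ$ is regular if and only if some $c\times c$ minor of $D^+G$ is not in $\gQ$. In that case the $c$ corresponding entries of $G$ generate $\gP\CC_\gQ$. In particular
$$(W_0,\dots,W_m)^{e_1}\subset\Delta^++\gP\qquad\text{for some }e_1\geq1.$$

Let $\mathcal H$ be the ideal of those $\delta\in\CC$ such that $\delta G\equiv DG\cdot v\bmod\gP^2$ for some column $v$ with entries in $\gP$. We claim that $\Delta^{e_2}\subset\mathcal H$ for some $e_2\geq1$. Let $\delta$ be a $c\times c$ minor of $DG$, coming from a subcolumn $G'$. By the criterion, $\delta^\mu G\equiv MG'\bmod\gP^2$ for some integer $\mu$ and some matrix $M$. Differentiating gives $\delta^\mu DG\equiv M\cdot DG'\bmod\gP$. By Cramer's rule, $DG'\cdot M'=\delta\,\mathrm{Id}$ for some matrix $M'$. Therefore
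$$DG\cdot(\delta^\mu M'G')\equiv\delta MG'\equiv\delta^{\mu+1}G\bmod\gP^2,$$
which proves the claim.

Put $C_1=6e_1e_2$ and $\kappa=e_1e_2s$. Let $y$ be as in the statement, so that $G(y)\equiv0\bmod\m^{6\kappa}$. Differentiating with respect to $T_j$, we get
$$\frac{\partial G}{\partial T_j}(y)\equiv-DG(y)\,\frac{\partial y}{\partial T_j}\bmod\m^{6\kappa-1}.$$
Hence $\m^{e_1s}\subset\Delta^+(y)+\gP(y)\subset\Delta(y)+\m^{6\kappa-1}$. By Nakayama's lemma $\m^{e_1s}\subset\Delta(y)$, and so $\m^\kappa\subset\mathcal H(y)$. By Nakayama's lemma again,
\begin{equation}\label{H}
\m^\kappa\subset\mathcal H(y')\qquad\text{whenever }y'\equiv y\bmod\m^{2\kappa}.
\end{equation}

Let $(\ovl R,\pi)$ be either $(R/(T_2^{3\kappa}),T_1)$ or $(R,T_2)$. Suppose that $y'\equiv y\bmod\m^{2\kappa}$ and $G(y')\equiv0\bmod\pi^\nu\ovl R$, with $\nu\geq3\kappa$. By (\ref{H}) there is a column $v$ over $R$ such that
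$$\pi^\kappa G(y')\equiv\pi^\nu DG(y')\,v\bmod\pi^{2\nu}\ovl R.$$
As $\pi$ is not a zero divisor in $\ovl R$, we may cancel $\pi^\kappa$. Taylor's formula then gives
$$G(y'-\pi^{\nu-\kappa}v)\equiv0\bmod\pi^{2\nu-2\kappa}\ovl R.$$
We have $\nu-\kappa\geq2\kappa$ and $2\nu-2\kappa>\nu$, so this step can be repeated. In the limit we obtain a point congruent to $y$ modulo $\m^{2\kappa}$ at which $G$ vanishes in $\ovl R$.

Since $\m^{6\kappa}\subset(T_1^{3\kappa},T_2^{3\kappa})$, we can apply this to the first pair, starting from $y$. We then apply it to the second pair, starting from the point just obtained. The result is the required zero.
\end{proof}

\begin{proof}[Proof of the proposition]
The integral scheme $\Spec(\BB/I)$ is of finite type over a complete local ring containing $\Q$. By Hironaka's theorem \cite[Main Theorem I]{Hi}, there is an ideal $J=(g_0,\dots,g_m)\supsetneq I$ such that the blowing up of $J/I$ is regular.

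Let $\gP$ be the kernel of the map $\BB[W]\to(\BB/I)[\tau]$ which sends $W_j$ to $g_j\tau$. It is a prime ideal containing $I$. It is generated by polynomials $G_l$, homogeneous in $W$ of degrees $d_l$, such that $G_l(X,g)\in I$. Outside $W=0$, the scheme it defines is a $\mathbb G_m$-bundle over the blowing up, hence is regular. Let $C_1$ be given by Lemma \ref{newton}, let $D$ bound the $d_l$, and put $C=2C_1+D+1$.

Let $x$ be as in the statement. Apply Lemma \ref{gcd} to the $g_j(x)$, with $s_0=i+r+1$. Since $I(x)\subset\m^{Cs}$, we have
$$h^{d_l}G_l(x,w)=G_l(x,hw)\equiv G_l(x,g(x))\equiv0\bmod\m^{(C-1)s}.$$
As $\ord h\leq s$, this gives $\gP(x,w)\subset\m^{2C_1s}$. By Lemma \ref{newton}, applied with $2s$ in place of $s$, the ideal $\gP$ has a zero $(\ovl x,\ovl w)$ congruent to $(x,w)$ modulo $\m^{2s}\subset\m^{i+1}$. Then $I(\ovl x)=0$.
\end{proof}

\begin{proof}[Proof of the theorem]
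If $I$ contains a non-zero element of $R$, then $\beta_I$ is bounded by the order of that element. We regard this as the case $d=-1$, and argue by induction on $d$.

There are primes $\p_1,\dots,\p_u$ containing $I$, not necessarily distinct, whose product lies in $I$. Since $\ord$ is a valuation, $\beta_I\leq\sum\beta_{\p_j}$. So we may assume that $I$ is prime and $I\cap R=0$.

Take $J$ and $C$ from Proposition \ref{loj}. The induction hypothesis applies to $J$, with $d-1$ in place of $d$. Put $r=\beta_J(i)$. If $J(x)\subset\m^{r+1}$, then $x$ is congruent modulo $\m^{i+1}$ to a zero of $J$, which is also a zero of $I$. Otherwise the proposition applies. Hence
$$\beta_I(i)\leq C^{\beta_J(i)+1}\big(i+\beta_J(i)+1\big).$$
If $d=0$, then $\beta_J$ is bounded, and we get an affine bound. If $d\geq1$, then $\beta_J(i)\leq\exp_{d-1}(a'i+b')$ for some $a',b'$, and we get a bound $\exp_d(ai+b)$.
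\end{proof}

\section{Applications: the critical dimension, diophantine approximation and analytic germs}

Together, the two theorems determine the complete local rings containing $\Q$ over which a general bound exists.

\begin{corollary}
Let $A$ be a complete Noetherian local ring containing $\Q$. The following are equivalent:
\begin{enumerate}
\item[(i)] there is a function $F$ such that, for every $n$ and every ideal $I$ of $A[X_1,\dots,X_n]$, we have $\beta_I(i)\leq F(i)$ for large $i$;
\item[(ii)] $\dim A\leq2$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\dim A\geq3$, choose a prime $\mathfrak q=(q_1,\dots,q_u)$ with $\dim A/\mathfrak q\geq3$. Let $P$ be given by Theorem \ref{main} for $A/\mathfrak q$ and $F+1$, and lift it to $\tilde P\in A[X]$. The Artin function of $\tilde P(X)+\sum q_jY_j$ is at least $\beta_P$. So (i) fails.

If $\dim A\leq2$, Cohen's theorem gives a finite local homomorphism $\OO_2\to A$. We have $\m^e\subset(T_1,T_2)A$ for some $e$. Write the module $A$ as the cokernel of a matrix $\Lambda$ over $\OO_2$, and express the unknowns in terms of its generators. Each equation $f_l=0$ becomes a system $\tilde f_l=\Lambda Y_l$ over $\OO_2$, with new unknowns $Y_l$. A solution of the original system modulo $\m^{eM}$ lifts to a solution of the new one modulo $(T_1,T_2)^M$, and exact solutions of the new system give exact solutions of the original one. So if $\tilde\beta$ is the Artin function of the new system, then $\beta_I\leq e(\tilde\beta+1)$. By Theorem \ref{two}, (i) holds with $F(i)=\exp_i(i)$.
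\end{proof}

Let $\K_N=\Frac\OO_N$. Let $\widehat\K_N$ be its completion for the valuation $\ord$, with valuation ring $\widehat V_N$. If $y\in\widehat\K_N\setminus\K_N$ is algebraic over $\K_N$, then $\ord(u/v-y)$ is bounded by an affine function of $\ord v$, for $u,v\in\OO_N$ \cite{R2}. Proposition 2.1 of \cite{R1} leads to the same question with a hypersurface in place of the point $y$. There, no inequality of any shape holds in general.

\begin{corollary}
Let $N\geq3$ and let $\gamma:\N\to\N$ be any function. There is a polynomial $Q\in\OO_N[Y_2,\dots,Y_n]$ without zeros over $\K_N$ which has the following property. For infinitely many $i$, there are $v,u_2,\dots,u_n\in\OO_N$ and a zero $y$ of $Q$ over $\widehat V_N$ such that
$$\ord v=i\qquad\text{and}\qquad\min_j\ord\left(\frac{u_j}{v}-y_j\right)\geq\gamma(i).$$
\end{corollary}

\begin{proof}
Take $P$ from Theorem \ref{main} with $F(i)=i\gamma(i)+i^2$. By Remark \ref{isol}, for each $i$ there is $x$ with $\min_j\ord x_j\leq i$ and $\ord P(x)\geq F(i)$. Multiplying $x$ by a power of $T_1$, we make this minimum equal to $i$. After renumbering, it is attained by $x_1$ for infinitely many $i$. Put $Q=P(1,Y_2,\dots,Y_n)$, $v=x_1$ and $u_j=x_j$. Then
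$$\ord Q(u/v)\geq i\gamma(i)+i^2-i\deg P.$$
For large $i$ this exceeds any given affine function of $\gamma(i)$. Greenberg's theorem for $\widehat V_N$ then provides $y$.
\end{proof}

Finally, consider a complex analytic germ defined by an ideal of $\mathbb C\{X\}$. Its $N$-th Artin function is the Artin function of the ideal this generates in $\OO_N[[X]]$, with $\Bbbk=\mathbb C$. These functions are analytic invariants of the germ \cite{R7}.

\begin{corollary}
The second Artin function of every complex analytic germ is bounded by an iterated exponential. For every function $F$, there is a germ of analytic hypersurface in $\mathbb C^{17}$ whose third Artin function is at least $F(i)$ for all $i\geq1$.
\end{corollary}

\begin{proof}
The first assertion is a case of Theorem \ref{two}. For the second, let $P(T,X)$ be the form with convergent coefficients given by Theorem \ref{main} for $\OO_3$ and the function $i\mapsto F(i+1)$. Consider the germ $P(S,X)=0$, where $S=(S_1,S_2,S_3)$ are three new unknowns.

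Let $i\geq1$. There is $x\not\equiv0\bmod\m^i$ with $\ord P(T,x)\geq F(i)$. So $(T,T_1x)$ is a solution modulo $\m^{F(i)}$, with coordinates in $\m$. Suppose that $(\ovl S,\ovl x)$ is an exact solution congruent to it modulo $\m^{i+1}$. Then $T\mapsto\ovl S$ is an automorphism of $\OO_3$, and hence $\ovl x=0$. This contradicts $T_1x\not\equiv0\bmod\m^{i+1}$.
\end{proof}

\begin{thebibliography}{FLST}
\bibitem[Ar1]{Ar1} M. Artin, Algebraic approximation of structures over complete local rings, \textit{Publ. Math. IHES} \textbf{36} (1969), 23--58.
\bibitem[Ar2]{Ar2} M. Artin, Construction techniques for algebraic spaces, \textit{Actes du Congr\`es International des Math\'ematiciens} (Nice, 1970), tome 1, 419--423.
\bibitem[De]{De} J. Denef, The Diophantine problem for polynomial rings and fields of rational functions, \textit{Trans. Amer. Math. Soc.} \textbf{242} (1978), 391--399.
\bibitem[El]{El} R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, \textit{Ann. Sci. \'Ecole Norm. Sup.} \textbf{6} (1973), 553--603.
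\bibitem[FLST]{FLST} E. Fuchs, M. Litman, J. H. Silverman, A. Tran, Orbits on K3 surfaces of Markoff type, arXiv:2201.12588.
\bibitem[Gh]{Gh} \'E. Ghys, Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e, \textit{Bol. Soc. Brasil. Mat.} \textbf{24} (1993), 137--178.
\bibitem[Gr]{Gr} M. J. Greenberg, Rational points in Henselian discrete valuation rings, \textit{Publ. Math. IHES} \textbf{31} (1966), 59--64.
\bibitem[Hi]{Hi} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, \textit{Ann. of Math.} \textbf{79} (1964), 109--326.
\bibitem[Kh]{Kh} A. G. Khovanskii, Newton polyhedra and the genus of complete intersections, \textit{Funct. Anal. Appl.} \textbf{12} (1978), 38--46.
\bibitem[KR]{KR} K. H. Kim, F. W. Roush, Diophantine unsolvability over $p$-adic function fields, \textit{J. Algebra} \textbf{176} (1995), 83--110.
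\bibitem[Ko]{Ko} J. Koll\'ar, \textit{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[LN]{LN} S. Lang, A. N\'eron, Rational points of abelian varieties over function fields, \textit{Amer. J. Math.} \textbf{81} (1959), 95--118.
\bibitem[La]{La} D. Lascar, Caract\`ere effectif des th\'eor\`emes d'approximation d'Artin, \textit{C. R. Acad. Sci. Paris} \textbf{287} (1978), 907--910.
\bibitem[LR]{LR} F. Loray, J. Rebelo, Minimal, rigid foliations by curves on $\mathbb{CP}^n$, \textit{J. Eur. Math. Soc.} \textbf{5} (2003), 147--201.
\bibitem[Ma]{Ma} H. Matsumura, \textit{Commutative algebra}, second edition, Benjamin/Cummings, 1980.
\bibitem[PP]{PP} G. Pfister, D. Popescu, Die strenge Approximationseigenschaft lokaler Ringe, \textit{Invent. Math.} \textbf{30} (1975), 145--174.
\bibitem[Po]{Po} D. Popescu, General N\'eron desingularization and approximation, \textit{Nagoya Math. J.} \textbf{104} (1986), 85--115.
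\bibitem[RR]{RR} J. Rebelo, R. Roeder, Dynamics of groups of automorphisms of character varieties and Fatou/Julia decomposition for Painlev\'e 6, arXiv:2104.09256.
\bibitem[R1]{R1} G. Rond, Sur la lin\'earit\'e de la fonction de Artin, arXiv:math/0412284.
\bibitem[R2]{R2} G. Rond, Approximation diophantienne dans les corps de s\'eries en plusieurs variables, arXiv:math/0505679.
\bibitem[R3]{R3} G. Rond, Bornes effectives des fonctions d'approximation des solutions formelles d'\'equations binomiales, arXiv:1301.2418.
\bibitem[R4]{R4} G. Rond, \L ojasiewicz inequality over the ring of power series in two variables, arXiv:1301.2419.
\bibitem[R5]{R5} G. Rond, Artin approximation, arXiv:1506.04717.
\bibitem[R6]{R6} G. Rond, Homomorphisms of local algebras in positive characteristic, arXiv:math/0612214.
\bibitem[R7]{R7} G. Rond, Exemples de fonctions de Artin de germes d'espaces analytiques, \textit{Adv. Stud. Pure Math.} \textbf{46} (2007), 197--210.
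\bibitem[Si]{Si} J. H. Silverman, \textit{The arithmetic of elliptic curves}, Springer, 1986.
\bibitem[Wa]{Wa} J. J. Wavrik, A theorem on solutions of analytic equations with applications to deformations of complex structures, \textit{Math. Ann.} \textbf{216} (1975), 127--142.
\end{thebibliography}

\end{document}
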